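\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,enumerate,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\par\noindent\textbf{Proof}\par\nobreak}{\hfill$\square$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\par\nobreak}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}

\title{Unitary Homotopy Quantum Field Theories in Odd Dimensions:\\ Formal Maps and Gauss Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homotopy Quantum Field Theories (HQFTs) of dimension 2 are classified by algebras built on a crossed module model of the target. We treat all odd dimensions $n=2q+1\geq5$ and arbitrary targets. We assume unitarity, but no extension to manifolds with corners. We prove that the closed manifold invariants of every simple such theory are those of a finite higher gauge theory coupled to an abelian Chern--Simons theory in the middle degree. The gauge fields, the finite abelian group and the action are all reconstructed from the theory. It follows that every unitary TQFT of odd dimension at least 5 represents every mapping class group through a finite group, and that its invariants lie in a single cyclotomic field.

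{\noindent\bf A. M. S. Classification:} Primary: 57R56. Secondary: 57R65, 55P65, 81T45.
\end{abstract}

\tableofcontents

\section{Introduction}

An HQFT is a field theory for manifolds carrying a map to a fixed target space, $X$, \cite{Tu,Ro}. When $X$ is a point, it is a TQFT in Atiyah's sense. The basic problem is to describe all such theories by algebraic data. In dimension 2 this has been done. Porter and Turaev, \cite{PT}, replace maps to a 2-type by \emph{formal maps}, that is, labellings of cells by elements of a crossed module, and classify the resulting theories by crossed $\mathcal{C}$-algebras (see also \cite{ST}). They point to higher dimensions, with longer algebraic models, as the natural continuation.

In higher dimensions there are two standard sources of examples:
\begin{itemize}
\item finite gauge theories, which sum over maps to a space with finitely many, finite, homotopy groups, \cite{Ye,Po,Qu,FHLT};
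\item in dimension $2q+1$, abelian Chern--Simons theories of a $q$-form field, whose invariants are Gauss sums, \cite{MOO,HS,Mo}.
\end{itemize}
In dimension 3 there are many others. Theories that extend to circles correspond to modular categories, \cite{BDSV,Lim}, and graded fusion categories give HQFTs with target a 2-type, \cite{SV}. Above dimension 3 the two sources, suitably coupled, are expected to give all semisimple theories. This has been established in low dimensions for topological orders, which come equipped with a higher category of defects: see \cite{LKW,JF} for dimension 4 and, closest to our result, Johnson-Freyd and Yu, \cite{JFY}, for dimension 5. Johnson-Freyd and Reutter have described a general answer of this shape, for fully extended theories, in lectures. Without any locality assumption, Reutter and Schommer-Pries, \cite{Re,RSP}, showed that semisimple theories of even dimension see only stable diffeomorphism classes.

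The difficulty is that an HQFT supplies only vector spaces for closed hypersurfaces and linear maps for cobordisms. There is no category of defects from which to read off a gauge group. We show that, in odd dimensions above 3, positivity and general position are enough to recover the gauge theory. Call an $n$-dimensional theory \emph{simple} if its state space on $S^{n-1}$, with the constant map, has dimension one. Every unitary TQFT is a finite direct sum of simple ones, \cite{Sa}. We will prove:

\head{Main Theorem}
\emph{Let $\tau$ be a simple unitary HQFT of dimension $n=2q+1\geq5$, with any path connected target $X$. There are a fibration $B\to BSO\times X$, whose fibre has finite homotopy groups vanishing in degrees $\geq q$, a local system $A$ of finite abelian groups on $B$, and a non-degenerate bordism character $\alpha$, such that
$$\tau(M)=\sum_{\ell}|\ell|\,Z(M,\ell)$$
for every closed $X$-manifold $M$. The sum is over homotopy classes of lifts of $M$ to $B$, weighted by homotopy cardinality. If $(M,\ell)$ bounds $W$, then $Z(M,\ell)$ is the normalised Gauss sum of $\alpha$ over $H_{q+1}(W;A)$. The triple $(B,A,\alpha)$ determines $Z$ up to a character of the bordism group $\Omega_n(B)$.}

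\medskip

The precise statement is Theorem \ref{main}. One consequence is that all mapping class groups act with finite projective image, and with finite image if $X$ is a point (Corollary \ref{finite}). This is false in dimension 3, \cite{Fu}.

Two things are not claimed. The theorem describes the invariants of closed manifolds, and hence the dimensions of state spaces and the characters of mapping class groups, but we do not construct an isomorphism of functors. Nor do we decide which triples $(B,A,\alpha)$ occur, beyond the necessary conditions contained in the theorem.

In section 2 we attach commutative $C^*$-algebras to complexes marked with $q$-spheres. In section 3 we show that their minimal projections are formal maps to a pair $(B,A)$. Section 4 introduces the Gauss sums, section 5 proves the Main Theorem, and section 6 gives applications. Several ideas come from elsewhere. Reconstructing a finite target from positivity goes back to Freedman, Lov\'asz and Schrijver, \cite{FLS}, for graphs. Algebras on boundaries of thickenings are used in \cite{Re,RSP}. Our construction of $B$ follows Brown, \cite{Br}. Evaluating a theory on a boundary by labelling the handles of a filling is the pattern of the Reshetikhin--Turaev and Crane--Yetter invariants.

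\section{Marked complexes and their sectors}

Throughout, $q\geq2$, $n=2q+1$, and $X$ is path connected. Manifolds are smooth, compact and oriented, and corners are smoothed without comment.

\subsection{Unitary HQFTs}

An \emph{$X$-manifold} is a manifold with a map to $X$. Closed $2q$-dimensional $X$-manifolds are the objects of a category whose morphisms are cobordisms over $X$, up to diffeomorphism and homotopy relative to the boundary. An \emph{$n$-dimensional HQFT}, $\tau$, is a symmetric monoidal functor from this category to finite dimensional complex vector spaces, \cite{Ro}. We write $V(\Sigma)$ for its value on an object, and $\tau(Y)\in V(\partial Y)$ for the vector of an $n$-dimensional $X$-manifold.

The theory is \emph{unitary} if it takes values in Hilbert spaces and reflected cobordisms give adjoint maps. Then $V(-\Sigma)$ is conjugate to $V(\Sigma)$, and $\tau(Y\cup-Y')=\langle\tau(Y),\tau(Y')\rangle$. We fix a simple unitary $\tau$.

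An \emph{embedding} $N\to Y$ of $n$-dimensional $X$-manifolds will mean an oriented embedding into the interior, together with a homotopy between the two maps $N\to X$. Given $v\in V(\partial N)$, the complement of $N$ produces a vector $\tau(Y;v)\in V(\partial Y)$, and we say that $v$ is \emph{inserted} in $Y$. This vector depends only on the isotopy class of the embedding, and inserting $\tau(N)$ changes nothing. We write $\tau(Y;v,v')$ for two disjoint insertions.

If $U$ is a $2q$-dimensional $X$-manifold, stacking makes $V(\partial(U\times I))$ an algebra with unit $\tau(U\times I)$. Reflection of $I$ gives an antilinear involution with $\langle a,b\rangle=\langle b^*a,1\rangle$. It is therefore a finite dimensional $C^*$-algebra, possibly zero. An embedding $U\to U'$ induces a unital $*$-homomorphism.

\subsection{Marked complexes}

Put $\Xi=BSO\times X$. The stable tangent bundle gives every $X$-manifold a map to $\Xi$, and boundaries inherit it using the outward normal. A map \emph{over} $\Xi$ includes a homotopy making the triangle commute.

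A \emph{marked sphere} in an $n$-dimensional $X$-manifold is an oriented embedding of $S^q\times D^{q+1}$, with a null-homotopy of the map to $X$ on it. It has parallel copies, given by small discs in $D^{q+1}$. Its \emph{negative} is obtained by reflecting both factors. The \emph{zero} sphere is the standard one in a small ball. Two marked spheres can be \emph{added} by taking their framed connected sum along an arc.

\head{Definition}
A \emph{marked complex} is a finite CW-complex $K$ of dimension at most $q$, with a map to $\Xi$ and a finite family of vertices, called \emph{marks} (repetitions are allowed). We write $K^-$ for its $(q-1)$-skeleton with the same marks, and $\bullet$ for a point with one mark.

Let $\cL_K$ be the local system on $K$ whose stalk at $y$ is the free abelian group on the homotopy classes of paths from $y$ to the marks. A \emph{morphism} $\varphi:K\to K'$ is a map over $\Xi$ together with, for each mark $p$ of $K$, an element of the stalk of $\cL_{K'}$ at $\varphi(p)$. Morphisms compose by substitution, and homotopies transport these elements. Morphisms from $K$ to an $X$-manifold with disjoint marked spheres are defined in the same way, the base points of the spheres serving as marks.

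\medskip

The \emph{thickening} $N(K)$ is the $n$-dimensional $X$-manifold with one $k$-handle for each $k$-cell and the given map to $\Xi$, together with a boundary connected summand $S^q\times D^{q+1}$ at each mark. In this range the attaching spheres and their framings are determined up to isotopy, cf. \cite{Wa}. If $\dim K\leq q-1$, the construction also works in dimension $2q$, so $N(K)=U(K)\times I$. We write $D(K)=\partial(N(K)\times I)$ for the double.

\begin{lemma}\label{embed}
Let $Y$ be an $n$-dimensional $X$-manifold with disjoint marked spheres, and let $\varphi:K\to Y$ be a morphism.
\begin{enumerate}[(a)]
\item If $\dim K\leq q-1$, the homotopy class of $\varphi$ determines an isotopy class of embeddings $N(K)\to Y$, compatibly with composition. For a morphism $K\to K'$ of such complexes, the embedding can be taken to be a product with $I$.
\item If $\dim K=q$, the embedding of $N(K^-)$ extends to an embedding of $N(K)$.
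\end{enumerate}
\end{lemma}

\begin{proof}
For each mark $p$, start with a zero sphere at $\varphi(p)$ and add to it, along the given paths, one parallel copy for each term of the formal sum. The resulting family of marked spheres is independent of the choices, for the following reasons.

Parallel copies are indexed by distinct points of $D^{q+1}$, and configuration spaces of such points are connected and simply connected. Since $q+2<n$, homotopies of arcs can be made to miss the spheres and each other. The feet of the tubes can be permuted, since $q\geq2$. The framing of an arc is unique up to a full twist. This twist can be taken in the group $SO(q)$ of rotations of $S^q$ about its base point, so it is undone by rotating the sphere at the end of the arc. Finally, the sum of a copy and an adjacent negative copy bounds a framed disc lying between them, so opposite terms cancel.

If $\dim K\leq q-1$, general position embeds $K$ in the complement of the spheres and turns homotopies of $K$ into isotopies there. The structure over $\Xi$ frames the handles uniquely, because $\pi_kSO(n-k)\to\pi_kSO$ is bijective for $k\leq q-1$. At a mark two frames have to be matched, and the only ambiguity is again a full twist. Parallel copies of a sum are sums of parallel copies, which gives compatibility with composition. The existence part of this argument also works in dimension $2q$, and (a) follows.

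For (b), general position embeds the $q$-cells. They can be framed as required because $\pi_kSO(q+1)\to\pi_kSO$ is bijective for $k=q-1$ and onto for $k=q$.
\end{proof}

\head{Remark}
The lemma fails for $q=1$, where the tubes can link the spheres. This is the point at which dimension 3 is excluded.

\subsection{Sectors}

For $\dim K\leq q-1$, put $\cO(K)=V(\partial N(K))$. By Lemma \ref{embed}, this is a homotopy functor to $C^*$-algebras. The multiplication is induced by the fold morphism $K\sqcup K\to K$, so it is commutative. We call the minimal projections $e_x$ of $\cO(K)$ its \emph{sectors}. They form an orthogonal basis, and they pull back along morphisms.

Now let $\dim K\leq q$, and let $x$ be a sector of $K^-$. Since $e_x=e_x^*e_x$, we may insert one factor in each half of the double, so
$$\mu_K(x):=\tau(D(K);e_x)=\|\tau(N(K);e_x)\|^2\geq0 .$$
We call $x$ a \emph{sector of $K$} if $\mu_K(x)>0$, and write $\cS(K)$ for the finite set of these. For $\dim K\leq q-1$ we have $\mu_K(x)=\|e_x\|^2$, so the two definitions agree.

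Let $\varphi:K_0\to K$ be cellular, let $x\in\cS(K)$, and let $y$ be a sector of $K_0^-$. Insert $e_x$ in one half of $D(K)$ and, using $\varphi$, insert $e_y$ in the other. By Lemma \ref{embed} the insertions multiply, so
\begin{equation}\label{pair}
\tau(D(K);e_x,e_y)=\begin{cases}\mu_K(x)&\text{if }y=\varphi^*x,\\0&\text{otherwise.}\end{cases}
\end{equation}
Hence $\varphi^*x$ depends only on the homotopy class of $\varphi$. If $y$ is not a sector of $K_0$, the left side vanishes by Lemma \ref{embed}(b). Thus $\cS$ is a contravariant homotopy functor on all marked complexes.

\begin{lemma}\label{glue}
Let $\dim K_0\leq q-1$.
\begin{enumerate}[(a)]
\item Let $\varphi:K_0\to K$ be a morphism, $x\in\cS(K)$ and $y=\varphi^*x$. The complement of $N(K_0)$ in $D(K)$, with $e_x$ inserted, gives the vector
$$\frac{\mu_K(x)}{\mu_{K_0}(y)}\,e_y\in\cO(K_0).$$
\item Let $K_0$ be a marked subcomplex of $K_2$. Form $K$ by attaching the remaining cells and marks of $K_2$ to $K_1$ along a cellular morphism $K_0\to K_1$. If $x_1\in\cS(K_1)$ and $x_2\in\cS(K_2)$ pull back to the same $x_0\in\cS(K_0)$, then
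$$\sum_{x}\mu_K(x)=\frac{\mu_{K_1}(x_1)\,\mu_{K_2}(x_2)}{\mu_{K_0}(x_0)},$$
where $x$ runs over the sectors of $K$ pulling back to $x_1$ and $x_2$. In particular, such a sector exists.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{pair} gives the inner products of the vector in (a) with the orthogonal basis of $\cO(K_0)$, which proves (a).

In (b), $N(K_2)\times I$ is obtained from $N(K_0)\times I$ by attaching handles to one end. Gluing it to $N(K_1)\times I$ along the other end gives $N(K)\times I$. So $D(K)$ is the union of the complements of $N(K_0)$ in $D(K_1)$ and in $D(K_2)$. Insert $e_{x_1}$ and $e_{x_2}$ in these two pieces. Together they are inserted by the morphism $K_1^-\sqcup K_2^-\to K$, so the result is the left hand side. By (a), it is also the right hand side.
\end{proof}

The morphism $\bullet\to\mathrm{pt}$ sending the mark to $0$ pulls the unique sector of a point back to a sector of $\bullet$, which we call $0$. Let $\omega\in\cO(\bullet)$ be the vector of the other filling, $D^{q+1}\times S^q$, of $\partial N(\bullet)$. Inserting $\omega$ performs surgery on a marked sphere.

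\begin{lemma}\label{zero}
The vector $\omega$ is a non-zero multiple of $e_0$. Let $r$ be a mark of $K$, and let $\rho:K\to K$ send $r$ to $0$ and fix everything else. If $x\in\cS(K)$ restricts to $0$ at $r$, then $\rho^*x=x$.
\end{lemma}

\begin{proof}
We may assume $\dim K\leq q-1$. For $a\in\cO(K)$, the product $\omega a$ is obtained by inserting $a$ and doing surgery on a parallel copy of the sphere at $r$. After the surgery, the sphere at $r$ is isotopic to the zero sphere across the new disc. Hence $\omega a=\omega\rho(a)$.

For $K=\bullet$, $\rho(a)$ is the scalar by which $a$ acts on $e_0$, so $\omega$ is a multiple of $e_0$. It is non-zero because $\langle\omega,1\rangle=\tau(S^n)>0$. In general we now have $e_0a=e_0\rho(a)$, which is the last assertion.
\end{proof}

\section{Sectors as formal maps}

\subsection{The representing space}

Let $B\to\Xi$ be a fibration whose fibre $F$ is connected and has $\pi_iF=0$ for $i\geq q$. Let $A$ be a local system of abelian groups on $B$.

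\head{Definition}
A \emph{formal map} on a marked complex, or on a manifold with marked spheres, is a lift $\ell$ to $B$ of its map to $\Xi$, together with a \emph{label} $a_p\in A_{\ell(p)}$ for each mark $p$. We write $\cM(K)$ for the space of formal maps on $K$. A morphism pulls back lifts by composition and labels by evaluating its formal sums.

\medskip

The extensions of a lift over a cell of dimension at least $q$ form an empty or contractible space, and this space is not empty in dimensions above $q$. So, for spaces with the same marks:
\begin{quote}
$(*)$ if $K\to Y$ is $(q-1)$-connected, then $\cM(Y)\to\cM(K)$ is an equivalence onto a union of components; if $K\to Y$ is $q$-connected, it is an equivalence.
\end{quote}

\begin{proposition}\label{rep}
There is such a pair $(B,A)$ with a natural bijection $\pi_0\cM(K)\cong\cS(K)$ for all marked complexes $K$.
\end{proposition}

\begin{proof}
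We first build an infinite marked complex $L$ of dimension at most $q$, with a compatible family $u$ of sectors on its finite subcomplexes, having the following property.
\begin{quote}
(E) Let $K_0\subset K_2$ be marked complexes with $\dim K_0\leq q-1$. If $\varphi:K_0\to L$ is a morphism and $x_2\in\cS(K_2)$ restricts to $\varphi^*u$, then $\varphi$ extends to a morphism $K_2\to L$ pulling $u$ back to $x_2$.
\end{quote}
Start with the empty complex. Given one such extension problem, attach $K_2$ along $\varphi$, which we may take to be cellular. For each finite subcomplex $K_1$ through which $\varphi$ factors, the sectors of $K_1\cup K_2$ extending $u$ and $x_2$ form a finite set, non-empty by Lemma \ref{glue}(b). The inverse limit of these sets is non-empty, so $u$ extends. Treat all the problems in turn by transfinite induction, and repeat the process countably many times. The union is $L$.

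Let $L\to B\to\Xi$ be the Moore--Postnikov factorisation in which $L\to B$ is $q$-connected and the fibre $F$ of $B\to\Xi$ has $\pi_iF=0$ for $i\geq q$. Since $q\geq2$, local systems on $L$ and on $B$ are the same.

An element $s$ of a stalk of $\cL_L$ is a morphism $\bullet\to L$. Let $R$ be the set of those $s$ for which $s^*u=0$. It is invariant under parallel transport. We claim that adding $s\in R$ to the image of a mark $p$ under $\varphi:K\to L$ does not change $\varphi^*u$.

To see this, give $K$ an extra mark $r$ at $p$, and extend $\varphi$ by $r\mapsto s$. Let $x$ be the resulting sector. The two sectors to be compared are the pullbacks of $x$ along $p\mapsto p$ and $p\mapsto p+r$. These morphisms become equal after composition with the morphism $\rho$ of Lemma \ref{zero}, and $\rho^*x=x$. This proves the claim. Applied to $K=\bullet$, it shows that $R$ is closed under sums and negatives. Put $A=\cL_L/R$.

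A morphism $\varphi:K\to L$ gives both a formal map and a sector $\varphi^*u$. Every component of $\cM(K)$ arises in this way, since $L\to B$ is $q$-connected. Every sector arises too, by (E) with $K_0$ empty. It remains to show that two morphisms $\varphi,\varphi'$ give the same component exactly when they give the same sector. By $(*)$ and the definition of $\cS$, we may assume $\dim K\leq q-1$.

If the components agree, then $\varphi$ and $\varphi'$ are homotopic after changing the images of marks by elements of $R$. The sectors agree by the claim.

Conversely, suppose both give the sector $x$. Apply (E) to $K\times\partial I\subset K\times I$, with marks at both ends and with the sector pulled back from $x$ by the projection. We obtain a homotopy from $\varphi$ to $\varphi'$ as maps over $\Xi$. For each mark $p$, the projection sends the formal sum $(p,1)-(p,0)$ to $0$. Hence the images of $p$ under $\varphi$ and $\varphi'$, compared along the homotopy, differ by an element of $R$, and the components agree.

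Taking $K$ to be a point shows that $F$ is connected.
\end{proof}

From now on we identify sectors with components of $\cM(K)$.

\begin{lemma}\label{fin}
The groups $\pi_iF$ and the stalks of $A$ are finite.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1F$, and let $K$ be a wedge of $m$ circles with the constant map to $\Xi$. The number of conjugation orbits on $\pi^m$ is
$$|\cS(K)|=\dim V(\partial N(K))=\tau\big(\#_m(S^1\times S^{n-2})\times S^1\big).$$
The last manifold is a chain of $m$ copies of one cobordism from $S^{n-2}\times S^1$ to itself, capped at both ends. So this number grows at most exponentially in $m$. If $\pi$ were infinite, it would be at least the number of partitions of a set with $m$ elements, since conjugation preserves equalities between coordinates. That grows faster than any exponential, so $\pi$ is finite.

The sets $\cS(S^i)=\pi_iF/\pi$, for $i\leq q-1$ and the constant map, and $\cS(\bullet)=A/\pi$ are finite. The lemma follows.
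\end{proof}

We write $|A|$ for the order of a stalk.

\subsection{The weights}

By Lemma \ref{fin}, each component $x$ of $\cM(K)$ has a \emph{homotopy cardinality}
$$|x|=\prod_{i\geq1}\big|\pi_i(\cM(K),x)\big|^{(-1)^i}.$$
We write $|F|$ for its value when $K$ is an unmarked point. In the situation of Lemma \ref{glue}(b), $\cM(K)$ is the homotopy pullback of $\cM(K_1)$ and $\cM(K_2)$ over $\cM(K_0)$. The exact homotopy sequence gives
\begin{equation}\label{card}
\sum_x|x|=|x_1|\,|x_2|/|x_0| .
\end{equation}

\begin{proposition}\label{weight}
There is a constant $c>0$ such that, with $\kappa=c^{(-1)^q}/|A|$,
$$\mu_K(x)=c^{\chi(K)}\kappa^{m}\,|x|$$
for every sector $x$ of a complex $K$ with $m$ marks. Moreover, $e_0=\kappa\,\omega$.
\end{proposition}

\begin{proof}
Put $r(x)=\mu_K(x)/|x|>0$. By Lemma \ref{glue}(b) and \eqref{card},
\begin{equation}\label{avg}
\text{the mean of }r(x)\text{ over the sectors above }(x_1,x_2)\text{, with weights }|x|\text{, is }\ \frac{r(x_1)r(x_2)}{r(x_0)} .
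\end{equation}
Build $K$ by adding its cells of dimension at most $q-1$ in increasing order, then its marks, then its $q$-cells. We show that each step multiplies $r$ by a constant.

Consider the addition of a $k$-cell $e$ to a complex $J$ with sector $x$. Apply \eqref{avg} with $K_0=S^{k-1}$ and $K_2=D^k$. The mean of $r$ over the extensions of $x$, if there are any, is $c_k\,r(x)$, where $c_k>0$ depends only on $k$. For $k=0$ or $k=q$ there is at most one extension, and we are done.

Let $1\leq k\leq q-1$. At the base point of the attaching map, wedge onto $J$ one $k$-sphere, constant over $\Xi$, for each element of $\pi_kF$. Extend $x$ to a sector $x^+$ of the resulting complex $J^+$ by letting each sphere represent its element. Any two extensions of $x^+$ over $e$ differ by an element of $\pi_kF$, so they are related by sliding $e$ over one of the new spheres. A handle slide is a diffeomorphism of the thickening, so it preserves $\mu$, and hence $r$. Therefore $r=c_k\,r(x^+)$ on \emph{every} extension of $x^+$ to $J^+\cup e$.

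Now let $x'$ be any extension of $x$ to $J\cup e$. Apply \eqref{avg} to $J\cup e$ and $J^+$, glued along $J$. It gives $c_k\,r(x^+)=r(x')r(x^+)/r(x)$, that is, $r(x')=c_k\,r(x)$.

The same argument applies to a new mark. Here $J^+$ has one extra mark for each element of $A$, labelled by that element, and we slide the new marked sphere over these. So $r$ is multiplied by a constant $\kappa$.

A point and a disc with three cells, of dimensions $0$, $k$ and $k+1$, have the same thickening. Thus $c_kc_{k+1}=1$ for $k<q$, and $c_k=c^{(-1)^k}$ with $c=c_0$. The manifold $S^q\times S^{q+1}$ is the double both of $\bullet$ and of the unmarked complex $S^q$. Computing its invariant in these two ways gives $c\,\kappa\,|A|\,|F|=c\,c_q\,|F|$, which determines $\kappa$. Finally, $\langle e_0,1\rangle=c\,\kappa\,|F|$ and $\langle\omega,1\rangle=\tau(S^n)=c\,|F|$, so $e_0=\kappa\,\omega$ by Lemma \ref{zero}.
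\end{proof}

\section{Gauss data}

A \emph{$B$-manifold} is an $X$-manifold with a lift $\ell$ to $B$, and $\Omega_*(B)$ denotes their bordism groups. Let $B_A\to B$ be the fibration with fibre $K(A,q+1)$, and with a zero section, that represents $H^{q+1}(-;A)$. An element of $\Omega_{n+1}(B_A)$ is represented by a closed $B$-manifold $(W,\ell)$ of dimension $n+1=2q+2$ and a class
$$x\in H^{q+1}(W;A)\cong H_{q+1}(W;A),$$
where the coefficients are pulled back along $\ell$.

\head{Definition}
A \emph{Gauss datum} consists of
\begin{enumerate}[(i)]
\item a fibration $B\to\Xi$ whose fibre is connected, with finite homotopy groups vanishing in degrees $\geq q$;
\item a local system $A$ of finite abelian groups on $B$;
\item a homomorphism $\alpha:\Omega_{n+1}(B_A)\to U(1)$ that is trivial on the zero section.
\end{enumerate}
If $W$ has boundary and $x\in H_{q+1}(W;A)$, let $\alpha(W,x)$ be the value of $\alpha$ on the double $\partial(W\times I)$, with $x$ placed in one half. The \emph{Gauss sum} of the $B$-manifold $W$ is
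\begin{equation}\label{gauss}
\Gamma(W,\ell)=|A|^{(-1)^q\chi(W)/2}\prod_{j>q+1}|H_j(W;A)|^{(-1)^{j-q-1}}\sum_{x\in H_{q+1}(W;A)}\alpha(W,x).
\end{equation}

\begin{lemma}\label{quad}
For a Gauss datum, there are an integer $\nu>0$ and a character $b$ of $H_0(B;A\otimes A)$ such that $\alpha^\nu=1$ and
$$\alpha(W,x+y)=\alpha(W,x)\,\alpha(W,y)\,b(x\cdot y),$$
where $x\cdot y$ is the intersection product. Moreover, $\Gamma(W,\ell)^{8\nu}$ is real and non-negative.
\end{lemma}

\begin{proof}
The reduced homology groups of $E=K(A,q+1)$ are finite. By the Serre and Atiyah--Hirzebruch spectral sequences, $\Omega_{n+1}(B_A,B)$ has bounded exponent. This gives $\nu$.

Stably, and fibrewise over $B$, the product $E\times E$ splits into a point, two copies of $E$, and $E\wedge E$. The class $[W,x+y]-[W,x]-[W,y]+[W,0]$ is the image, under addition, of the component of $[W,(x,y)]$ in the last summand. The space $E\wedge E$ is $n$-connected with $\pi_{n+1}=A\otimes A$. So that summand of the bordism group is $H_0(B;A\otimes A)$, and the component is $x\cdot y$. This gives $b$.

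Put $\beta(x,y)=b(x\cdot y)$. The sum in \eqref{gauss} vanishes unless $\alpha(W,-)$ is trivial on the radical of $\beta$, in which case we may divide by the radical. Then $\alpha(W,x)=f(x)\beta(x,y)$ for some $y$ and some homogeneous quadratic refinement $f$ of $\beta$. The sum is $f(y)^{-1}\sum_xf(x)$. Here $f(y)^2=\beta(y,y)$, and $(\sum_x f(x))^8>0$ by the Gauss--Milgram formula, \cite[Appendix 4]{MH}.
\end{proof}

We call the datum \emph{non-degenerate} if $b$ gives a perfect pairing on the stalks of $A$.

\section{A classification of unitary HQFTs}

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $\tau$ be a simple unitary HQFT of dimension $n=2q+1\geq5$ with path connected target $X$. There are a non-degenerate Gauss datum $(B,A,\alpha)$ and a complex valued invariant $Z$ of closed $n$-dimensional $B$-manifolds such that
\begin{enumerate}[(a)]
\item $\tau(M)=\sum_{\ell\in\pi_0\cM(M)}|\ell|\,Z(M,\ell)$ for every closed $X$-manifold $M$;
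\item $Z(\emptyset)=1$, $Z$ is multiplicative under disjoint union, and $Z(-M,\ell)=\overline{Z(M,\ell)}$;
\item $Z(\partial W,\ell)=\Gamma(W,\ell)$ for every $(n+1)$-dimensional $B$-manifold $W$.
\end{enumerate}
Any two invariants satisfying (b) and (c) for the same datum differ by a character $\Omega_n(B)\to U(1)$.
\end{theorem}

In particular, $\Gamma(W,\ell)=1$ whenever $W$ is closed. We take $B$ and $A$ from Proposition \ref{rep}. It remains to construct $Z$ and $\alpha$.

\subsection{Surgery below the middle dimension}

Let $M$ be a closed $n$-dimensional $X$-manifold with a finite family of disjoint marked spheres. Choose a $(q-1)$-connected map $K\to M$, where $\dim K\leq q-1$ and the marks of $K$ are the base points of the spheres. By $(*)$, a component $x$ of $\cM(M)$ is a sector of $K$, with the same homotopy cardinality. Define
$$Z(M,x)=\tau(M;e_x)/|x| .$$

A sector $y$ of $K$ that does not come from $M$ has $\tau(M;e_y)=0$. Indeed, suppose first that $K$ is the $(q-1)$-skeleton of a triangulation. By $(*)$, $y$ is not a sector of the $q$-skeleton, and we apply Lemma \ref{embed}(b). Any other $K$ maps to such a skeleton, $K'$, compatibly with the maps to $M$. Then $e_y$ goes to the sum of the sectors of $K'$ above $y$. At most one of these comes from $M$, and none does unless $y$ does. This proves the assertion, and also shows that $Z(M,x)$ is independent of $K$.

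The $e_y$ add up to $1$, so Theorem \ref{main}(a) holds. Part (b) holds because $\tau$ is monoidal and unitary, and $e_x^*=e_x$. If $x=(\ell,a)$, then $|x|/|\ell|$ is the number of labellings equivalent to $a$ under automorphisms of $\ell$. Forgetting the marks therefore gives
\begin{equation}\label{forget}
Z(M,\ell)=\sum_aZ(M,\ell,a),
\end{equation}
the sum being over all labellings of the marked spheres.

\begin{lemma}\label{surg}
Let $T$ be a cobordism over $X$ from $M$ to $M'$ with a single handle, of index $k\leq q$, attached away from the marked spheres. For each formal map $x$ on $T$,
$$Z(M',x)=c^{(-1)^k}Z(M,x).$$
\end{lemma}

\begin{proof}
For $k=0$ this says that $Z(S^n)=c$, which is Proposition \ref{weight}. Otherwise choose $K\to M$ as above. Since $k-1\leq q-1$, we can isotope the attaching sphere into $N=N(K)$. Let $N'$ be the result of the surgery on $N$, and let $K'=K\cup e^k$. Then
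$$M'=(M\setminus N)\cup N',\qquad D(K')=N'\cup-N .$$
The complex $(K')^-$ embeds in $N'$. Its map to $M'$ is $(q-1)$-connected, since its map to $T$ is, and $M'\to T$ is $(n-k)$-connected.

Let $y'$ and $y$ be the restrictions of $x$ to $K'$ and $K$. By Lemma \ref{glue}(a) and Proposition \ref{weight},
$$\tau(N';e_{y'})=\frac{\mu_{K'}(y')}{\mu_K(y)}\,e_y=c^{(-1)^k}\frac{|y'|}{|y|}\,e_y .$$
Glue on $M\setminus N$ and divide by $|y'|$.
\end{proof}

\subsection{Labelled handlebodies}

Let $(W,\ell)$ be an $(n+1)$-dimensional $B$-manifold with a handle decomposition whose indices are at most $q+1$. Orient the cores of the $(q+1)$-handles. By general position their belt spheres all survive in $\partial W$. They are marked spheres, the handles supplying the framings and null-homotopies, and reversing a core replaces its belt sphere by the negative. A labelling of the belt spheres is thus the same as a cellular chain $x\in C_{q+1}(W;A)$.

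Let $h_k$ be the number of $k$-handles, let $\chi_0=\sum_{k\leq q}(-1)^kh_k$, and put
\begin{equation}\label{theta}
\theta(W,x)=c^{-\chi_0}\,\kappa^{-h_{q+1}}\,Z(\partial W,\ell,x).
\end{equation}
This depends on the decomposition only through its family of belt spheres, since that family and $\chi(W)$ determine the exponents.

\begin{lemma}\label{handles}
\begin{enumerate}[(a)]
\item The number $\theta$ is multiplicative under disjoint union. It is unchanged by attaching a handle of index at most $q$, or a $(q+1)$-handle with coefficient $0$. In particular, $\theta(W,0)=1$.
\item If $x$ is not a cycle, then $\theta(W,x)=0$.
\item Sliding one $(q+1)$-handle over another does not change $\theta$, provided that $x$ is rewritten in the new basis.
\item Let $W_1=W\natural(S^{q+1}\times D^{q+1})$, with one new $(q+1)$-handle $h$, and let the map to $X$ be null-homotopic on the new summand. Then $\theta(W_1,x+ah)=\theta(W,x)$ for all $a\in A$.
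\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiplicativity is clear, and handles of index at most $q$ are covered by Lemma \ref{surg}. Let $W_1$ be obtained by attaching a $(q+1)$-handle. A complex $K\to\partial W$ as above can be chosen to miss the attaching sphere, and with one more mark it serves for $\partial W_1$. The sector $(x,0)$ has the same homotopy cardinality as $x$, and its projection is $e_xe_0=\kappa\,e_x\omega$. Inserting $\omega$ on the new belt sphere undoes the surgery. Hence $Z(\partial W_1,x,0)=\kappa\,Z(\partial W,x)$.

(b) Order the handles by index, and let $h$ be a $q$-handle. Its belt sphere has dimension $q+1$, and meets the attaching spheres of the $(q+1)$-handles transversally in finitely many points. In $\partial W$ it becomes a punctured sphere. The boundary components are parallel copies of marked spheres, with the signs of the intersection points. Cutting along arcs turns the punctured sphere into a framed disc, whose boundary $S$ is the sum of these copies. The label of $S$ in the sector $x$ is therefore the coefficient of $h$ in $\partial x$.

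If this coefficient is non-zero, inserting $1-e_0$ on $S$, alongside $e_x$, changes nothing. On the other hand, the disc misses the marked spheres themselves, and by general position it misses $K$. The null-homotopy on $S$ agrees with the one given by the disc, since both can be taken in the handle $h$. So $S$ is isotopic to a zero sphere away from $N(K)$. Inserting $1-e_0$ on a zero sphere gives $0$.

(c) Sliding $h_1$ over $h_2$ leaves $W$ unchanged and replaces the basis element $h_1$ by $h_1\pm h_2$, transported along a path. It replaces the co-core of $h_2$ by its boundary connected sum with a parallel copy of the co-core of $h_1$, with the opposite sign. So the new belt spheres are obtained from the old ones by the automorphism $p_2\mapsto p_2\mp p_1$ of the marked complex $K$. By naturality in Proposition \ref{rep}, this carries the sector given by the new coordinates of $x$ to the sector given by the old ones. The same vector is inserted in both cases.

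(d) By (a) we may assume that $W$ is a ball, since a boundary connected sum is a disjoint union with a 1-handle attached. Then $\partial W_1=D(\bullet)$, and the belt sphere is its marked sphere. By Proposition \ref{weight}, $Z(\partial W_1,a)=c\kappa$, so $\theta=1$.
\end{proof}

We can now evaluate the constants. Decompose a ball with a 0-handle and a cancelling pair of indices $q$ and $q+1$. Its only cycle is $0$, so \eqref{forget} and Lemma \ref{handles} give $c=Z(S^n)=c\cdot c^{(-1)^q}\kappa$. Together with Proposition \ref{weight}, this yields
\begin{equation}\label{const}
\kappa=c^{(-1)^{q+1}},\qquad c=|A|^{(-1)^q/2}.
\end{equation}

Now let $W$ be any $(n+1)$-dimensional $B$-manifold. Choose a handle decomposition ordered by index, and let $W'$ be the union of the handles of index at most $q+1$. For a cycle $x\in C_{q+1}(W;A)$, put $\theta(W,x)=\theta(W',x)$.

\begin{proposition}\label{local}
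The number $\theta(W,x)$ depends only on the $B$-manifold $W$ and the class of $x$ in $H_{q+1}(W;A)$. If $W_0\subset W$ has codimension $0$ and $x$ is the image of $x_0\in H_{q+1}(W_0;A)$, then $\theta(W,x)=\theta(W_0,x_0)$.
\end{proposition}

\begin{proof}
First fix the decomposition. Let $e$ be a $(q+2)$-handle with framed attaching sphere $S\subset\partial W'$. Inside a collar of $W'$, attach a new $(q+1)$-handle $h$ along a small $q$-sphere in $S$, with the framing induced by $S$. This $q$-sphere bounds two discs in $S$. The small disc shows that $h$ is trivial in the sense of Lemma \ref{handles}(d).

Shrinking the $q$-sphere across the large disc instead slides $h$ over the $(q+1)$-handles that $S$ meets. With a suitable orientation, the resulting handle represents $h+\partial e$. It is also trivial, the map to $X$ being null-homotopic on it because of $e$. Parts (c) and (d) of the lemma now give
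$$\theta(W',x)=\theta\big(W'\cup h,\;x+a(h+\partial e)\big)=\theta(W',x+a\,\partial e).$$
So $\theta$ depends only on the homology class.

By Cerf's theorem, \cite{Ce}, \cite[Theorem 4.2.12]{GS}, any two ordered handle decompositions of $W$ are related by isotopies, slides between handles of equal index, and creations and cancellations of complementary pairs. Isotopies do not affect $\theta$, nor do slides of index other than $q+1$. Slides of index $q+1$ are covered by (c). Creating a pair of indices $k,k+1$ is covered by (a) if $k\leq q$ and by (d) if $k=q+1$, and it does not change $W'$ if $k>q+1$.

For the last assertion, shrink $W_0$ into the interior, extend a decomposition of $W_0$ to $W$, and reorder. Then $W'$ is obtained from $W_0'$ by attaching handles of index at most $q+1$ that do not occur in $x$, and (a) applies.
\end{proof}

\begin{proposition}\label{bord}
There is a homomorphism $\alpha:\Omega_{n+1}(B_A)\to U(1)$, trivial on the zero section, such that $\theta(W,x)=\alpha(W,x)$ for all $W$ and $x$.
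\end{proposition}

\begin{proof}
A bordism between closed $B_A$-manifolds is a composite of bordisms with one handle. Let $T$ be one of these, from $(W_1,x_1)$ to $(W_2,x_2)$. Write $T=(W_0\times I)\cup H$, where $H$ is a ball and $W_0$ is the common part of $W_1$ and $W_2$. The class in $H^{q+1}(T;A)$ vanishes on $H$, so it comes from an element $x_0$ of
$$H^{q+1}(T,H;A)\cong H^{q+1}(W_0,\partial W_0;A)\cong H_{q+1}(W_0;A).$$
Both $x_1$ and $x_2$ are images of $x_0$. By Proposition \ref{local}, $\theta(W_1,x_1)=\theta(W_2,x_2)$.

So $\theta$ is a multiplicative function on the group $\Omega_{n+1}(B_A)$, equal to $1$ on the zero section. It factors through the torsion group $\Omega_{n+1}(B_A,B)$, so its values are roots of unity. Call it $\alpha$. For $W$ with boundary, apply Proposition \ref{local} to the inclusion of $W$ in its double.
\end{proof}

\subsection{Proof of Main Theorem}

Parts (a) and (b) were proved in section 5.2. For (c), let $W$, $W'$ and $h_j$ be as above. Write $C_j=C_j(W;A)$, so that $|C_j|=|A|^{h_j}$. By \eqref{forget}, \eqref{theta}, \eqref{const}, Lemma \ref{handles}(b) and Proposition \ref{bord},
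$$Z(\partial W',\ell)=c^{\chi(W')}\,|\partial C_{q+2}|\sum_{x\in H_{q+1}(W;A)}\alpha(W,x).$$
Read backwards, a handle of index $j\geq q+2$ has index $n+1-j\leq q$, which has the same parity as $j$. By Lemma \ref{surg} and (b), attaching it multiplies the value of $Z$ on the boundary by
$$c^{-(-1)^j}=c^{(-1)^j}\,|A|^{(-1)^{j-q-1}}.$$
Hence
$$Z(\partial W,\ell)=c^{\chi(W)}\,|\partial C_{q+2}|\prod_{j>q+1}|C_j|^{(-1)^{j-q-1}}\sum_{x\in H_{q+1}(W;A)}\alpha(W,x).$$
Since $|C_j|=|H_j|\,|\partial C_{j+1}|\,|\partial C_j|$, the product telescopes and this is $\Gamma(W,\ell)$.

For non-degeneracy, take $W=S^{q+1}\times S^{q+1}$ with its standard stable framing and the constant lift. By Proposition \ref{local} and Lemma \ref{handles}(d), $\alpha$ is $1$ on every class carried by one factor. By Lemma \ref{quad}, the sum in \eqref{gauss} is then $|A|\,|A_0|$, where $A_0$ is the radical of $b$. The two factors in front of it are $|A|^{(-1)^q-1}$ and $|A|^{(-1)^{q+1}}$. So $1=Z(\emptyset)=\Gamma(W)=|A_0|$.

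Finally, let $Z$ and $Z'$ both satisfy (b) and (c). If the $B$-manifolds $M$ and $M_0$ are bordant, then
$$Z(M)\overline{Z(M_0)}=Z'(M)\overline{Z'(M_0)}.$$
Taking $M_0=M$ shows that $|Z|=|Z'|$. It follows that, where it is defined, $Z'/Z$ has modulus one and depends only on the bordism class. The classes on which it is defined form a subgroup of $\Omega_n(B)$, and it is a character of that subgroup. As $U(1)$ is divisible, the character extends to $\Omega_n(B)$. \hfill$\square$

\section{Applications}

\subsection{Values of the invariants}

\begin{corollary}\label{values}
Either $Z(M,\ell)=0$, or
$$|Z(M,\ell)|^2=\prod_{j\geq q+1}|H_j(M;A)|^{(-1)^{j-q-1}}.$$
There is an integer $d>0$, depending only on $\tau$, such that $Z(M,\ell)^d\geq0$ whenever $M$ bounds as an $X$-manifold. If $X$ is a point, this holds for all $M$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(c) to $M\times I$, which has Euler characteristic zero. Its intersection form vanishes, so $\alpha(M\times I,-)$ is a character, by Lemma \ref{quad}. Its sum is $0$ or $|H_{q+1}(M;A)|$.

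The reduced homology groups of $F$ are finite. By the same spectral sequences as in Lemma \ref{quad}, the kernel of $\Omega_n(B)\to\Omega_n^{SO}(X)$ is killed by some integer $t$. If $M$ bounds over $X$, then $t$ copies of $(M,\ell)$ bound over $B$, and we may take $d=8\nu t$ by Lemma \ref{quad}. If $X$ is a point, $\Omega_n^{SO}$ is finite because $n$ is odd, so we may choose $t$ to kill all of $\Omega_n(B)$.
\end{proof}

\subsection{Mapping class groups}

The \emph{mapping class group} of a closed $X$-manifold $(\Sigma,g)$ of dimension $2q$ consists of the isotopy classes of pairs formed by an oriented diffeomorphism $f$ and a homotopy from $gf$ to $g$. It acts unitarily on $V(\Sigma)$. The trace of an element is $\tau(M_f)$, where $M_f$ is its mapping torus.

\begin{corollary}\label{finite}
Let $n\geq5$ be odd.
\begin{enumerate}[(a)]
\item For a simple unitary $n$-dimensional HQFT with any path connected target, every mapping class group has finite image in the projective unitary group of its state space.
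\item For any unitary $n$-dimensional TQFT, every mapping class group has finite image in the unitary group of its state space. The invariants of all closed manifolds lie in one cyclotomic field.
\end{enumerate}
\end{corollary}

\begin{proof}
A subgroup of a unitary group on which the trace takes finitely many values is discrete, and hence finite.

(a) Up to homotopy, $M_f$ is a complex with twice as many cells as $\Sigma$. By obstruction theory, the number of components of $\cM(M_f)$ and the orders of its homotopy groups are bounded independently of $f$. So are the orders of the groups $H_j(M_f;A)$. The manifold $M_f\sqcup-M_f$ bounds over $X$. By Corollary \ref{values}, the numbers $Z(M_f,\ell)\overline{Z(M_f,\ell')}$ therefore lie in a finite set. By Theorem \ref{main}(a), so do the numbers $|\tau(M_f)|^2$. These are the traces of the action on $\mathrm{End}\,V(\Sigma)$, whose image is the projective image.

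(b) The sphere algebra is a commutative $C^*$-algebra, so the theory is a finite direct sum of simple unitary ones, \cite{Sa}. It is enough to treat connected manifolds, and thus one summand. By the last part of Corollary \ref{values}, the argument in (a) now applies to $\tau(M_f)$ itself. Each $Z(M,\ell)$ lies in the field generated by the $d$-th roots of unity and the square roots of the primes dividing $|A|$. This field is contained in a cyclotomic field, and the weights $|\ell|$ are rational.
\end{proof}

\subsection{Dimension 5 and crossed modules}

Take $q=2$ and let $X$ be a point. Then $F=K(\pi,1)$ for a finite group $\pi$. The fibration $B\to BSO$ is classified by an element of $H^2(BSO;Z(\pi))$, where $Z(\pi)$ is the centre, that is, by a central element of order at most $2$.

Suppose this element is trivial. Then $B=BSO\times B\pi$, and $A$ is a finite $\pi$-module with an invariant, perfect, skew-symmetric pairing. A marked 1-complex is a graph with 2-spheres attached, and a sector labels its edges by $\pi$ and its spheres by $A$, up to gauge equivalence. This is an equivalence class of cellular formal maps, in the sense of \cite{PT}, to the crossed module $(A,\pi,0)$. In dimension 2 a crossed module is given in advance, as a model of the target. In dimension 5 a finite one is produced by the field theory itself, even when the target is a point.

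\end{document}
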